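# Projective manifolds with almost nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper concerns the Albanese map $\alpha:X\to \mathrm{Alb}(X)$ of a projective manifold whose Ricci curvature has a small negative part. In differential geometry smallness is measured against the diameter: one asks for $\mathrm{Ric}\cdot\mathrm{diam}^2\ge-\varepsilon$. In algebraic geometry one asks that $-K_X$ be nef, that is, that $-K_X+A$ be ample for *every* ample $\mathbf Q$-divisor $A$. We show that one metric, or one divisor $A$, is enough to make $\alpha$ smooth.

Demailly, Peternell and Schneider [DPS93] conjectured that $\alpha$ is a surjective submersion if $-K_X$ is nef. Zhang [Zh96] proved surjectivity, and Peternell and Serrano [PS98] proved smoothness for threefolds. Cao [Ca19] showed that $\alpha$ is locally trivial in every dimension, and Cao and Höring [CH19] split the universal cover. The Kähler case is due to Matsumura, Wang, Wu and Zhang [MWWZ25]. None of these results allows a fixed positive error.

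On the Riemannian side, Yamaguchi [Ya88, Ya91] proved that a closed manifold of almost nonnegative Ricci curvature fibers over a torus of dimension $b_1$, provided that the sectional curvature is suitably bounded. Anderson [An92] showed that this fails under the Ricci bound alone. The recent fibration theorems of [HHWZ26] therefore assume some local regularity of the metric. For polarized Kähler metrics no such assumption is needed.

**Theorem A.** *For every $n$ there is $\varepsilon(n)>0$ with the following property. Let $X$ be a projective manifold of dimension $n$, and let $\omega$ be a Kähler metric whose class lies in the real Néron–Severi space, for instance a Hodge metric. If*
$$\mathrm{diam}(X,\omega)^2\cdot\mathrm{Ric}(\omega)\ge-\varepsilon(n)\,\omega,$$
*then the Albanese map of $X$ is a surjective submersion.*

In particular $X$ is a differentiable fiber bundle over a torus of dimension $b_1(X)$, and no non-zero harmonic 1-form has a zero. No lower volume bound is assumed.

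We deduce this from an algebraic statement. For an ample $\mathbf Q$-divisor $A$, let $\nu(A)$ be the supremum of the Lelong numbers, at all points, of all closed positive currents in $c_1(A)$.

**Theorem B.** *For every $n$ there is $\varepsilon'(n)>0$ with the following property. Let $X$ be a projective manifold of dimension $n$. If $-K_X+A$ is nef for one ample $\mathbf Q$-divisor $A$ with $\nu(A)\le\varepsilon'(n)$, then the Albanese map of $X$ is a surjective submersion.*

Since $\nu(tA)=t\nu(A)$, this contains the case of nef $-K_X$.

One may hope for more. We do not prove that $\alpha$ is locally trivial, and we do not know whether the hypotheses force $-K_X$ to be nef. Transcendental Kähler classes also remain open.

Here is the method. Section 1 bounds Lelong numbers by the diameter, which reduces Theorem A to Theorem B. After that we use one principle repeatedly: a section of a line bundle dominated by a bounded multiple of $A$ has no zeros, because orders of vanishing are integers.

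In Section 2 we decompose $X$ birationally into a tower of Fano fibrations, as Birkar, Di Cerbo and Svaldi [BDS24] do for boundedness questions, and cut the tower into blocks. In Section 3 each block is shown to be birationally a fiber bundle. This follows Cao's use of flat direct images, although ours are only almost flat. In Section 4 we show that a minimal structure group preserves the divisors of $X$ lost in this process. In Section 5 we lift the translations of $\mathrm{Alb}(X)$, locally on $X$, through the blocks.

We use two results from preprints. One is Birkar's theorem on singularities of Fano fibrations, stated in (0.3). The other is effective nonvanishing, stated in (0.4) and used only in Lemma 5.2.

## 0. Preliminaries

**(0.1)** Divisors have rational coefficients, $\sim$ is $\mathbf Q$-linear equivalence, and $D=D^+-D^-$ is the decomposition into positive and negative parts. We often omit pull-back symbols. The boundary of a sub-pair, however, is always transferred *crepantly* to other models and keeps its name. The log discrepancy $a(v,V,\Theta)$ is homogeneous in the valuation $v$, and is zero for the trivial valuation.

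Metrics on sheaves are singular hermitian metrics, and semipositivity is meant in the sense of Griffiths [HPS18]. It passes to tensor products, quotients, determinants and dominant pull-backs. We write $\mathcal E\langle S\rangle$ for the formal twist by a $\mathbf Q$-line bundle $S$. The Lelong number of $\log|z|^2$ is $1$.

**(0.2)** Given $d$ and $\delta>0$, there are $m$, $C$ and a rational $c\in(0,1)$ with the following property [Bi21, Theorems 1.1 and 1.8]. Let $F$ be a Fano variety of dimension $d$, with $(F,B)$ $\delta$-lc and $K_F+B\sim0$. Then $-mK_F$ is very ample of degree at most $C$, and $(F,B+cD)$ is klt for every effective $D\sim-K_F$.

**(0.3)** Let $g:V\to Y$ be a fibration of normal projective varieties and $(V,\Theta)$ a sub-pair with $K_V+\Theta\sim g^*L$. Assume that its generic fiber is crepant to a klt pair with effective boundary. On every resolution $Y'$ of $Y$ one has the canonical bundle formula [Am04]
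$$L\sim K_{Y'}+\Theta_{Y'}+M_{Y'} .$$
The moduli part $M_{Y'}$ is pseudoeffective. On high models it is nef and compatible with pull-back.

Suppose that a prime divisor over $V$ has coefficient $\theta$ in $\Theta$, and that its valuation restricts to $m\cdot\mathrm{ord}_w$. Then the coefficient of $w$ in the discriminant $\Theta_{Y'}$ is at least $1-(1-\theta)/m\ge\theta/m$.

If $(V,\Theta)$ is a $\delta$-lc pair and $-K_V$ is $g$-ample, then all coefficients of all $\Theta_{Y'}$ are at most $1-\delta'$, where $\delta'>0$ depends only on $\delta$ and $\dim V$ [Bi23, Theorem 1.1].

**(0.4)** For every $d$ there is $N>0$ such that $|NK_Z|\ne\emptyset$ for every projective klt variety $Z$ of dimension $d$ with $K_Z$ pseudoeffective. This is a case of [HLS26, Corollary 1.2], which builds on the good minimal model theorem of OpenAI and of Hu, Ji and Liu. For $d\le3$ see also [CHL24].

**(0.5)** Let $g:V\to Y$ be a projective surjective morphism of connected complex manifolds.

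(a) If $V,Y$ are projective, $g$ is a fibration and $(V,\Theta)$ is a klt pair, then $g_*(k(K_{V/Y}+\Theta))$ is weakly positive for divisible $k$ [Fu17, Theorem 1.1].

(b) If $(L,h)$ is a semipositive line bundle, then the $L^2$ metric on $g_*((K_{V/Y}+L)\otimes\mathcal J(h))$ is semipositive and has the *minimal extension property* [PT18], [HPS18, Theorem 21.1]. In particular, for almost every $z$, a unit vector at $z$ extends over any coordinate ball centered at $z$ with mean square norm at most $1$.

(c) Let $g$ be a fibration and $\Theta$ a semipositive $\mathbf Q$-line bundle with trivial multiplier ideal on almost every fiber. Then $g_*(k(K_{V/Y}+\Theta))$ has a semipositive metric for divisible $k$ [PT18, Theorem 5.1.2].

The metrics in (b) and (c) are canonical, so both statements allow twists by $\mathbf Q$-line bundles on $Y$. We also need two results of Campana and Păun [CP19, Theorems 1.1 and 3.4], for $V$ projective.

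(d) A foliation with positive minimal slope with respect to a movable class is algebraically integrable. If $(V,\Theta)$ is a log smooth klt pair with $K_V+\Theta$ pseudoeffective, then $K_{\mathcal G}+\Theta$ is pseudoeffective for every algebraically integrable foliation $\mathcal G$.

The next lemma is a variant of the flatness argument of Cao and Păun, explained in [HPS18].

**0.6 Lemma.** *Let $\mathcal G$ be a reflexive sheaf of rank $\rho$ on a ball.*

*(1) Let $\mathcal F\subset\mathcal G$ have rank $\rho$ and carry a semipositive metric with the minimal extension property. If the induced weight $\varphi$ on $\det\mathcal G$ has Lelong number $<1$ at $0$, then $\mathcal F=\mathcal G$ is free near $0$.*

*(2) Let $\mathcal G$ carry a semipositive metric $h$ outside a set of codimension two. If the weight of $\det h$ has Lelong number $<1/(\rho+1)$ at $0$, then $\mathcal G$ is free near $0$.*

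**Proof.** (1) For almost every $z$ near $0$, extend an orthonormal frame at $z$ to sections $s_1,\dots,s_\rho$ on a ball of fixed radius. Regard $u_z=s_1\wedge\dots\wedge s_\rho$ as a holomorphic function. Then
$$|u_z(z)|^2=e^{\varphi(z)},\qquad |u_z|^{2/\rho}e^{-\varphi/\rho}\le\sum|s_i|^2 .$$
As $\varphi$ is bounded above, the $u_z$ are uniformly bounded near $0$. If they all vanished at $0$, we would get $e^{\varphi(z)}\le C|z|^2$, contrary to the hypothesis. So near $0$ some map $\mathcal O^\rho\to\mathcal F\subset\mathcal G$ is an isomorphism in codimension one, hence an isomorphism.

(2) Let $\xi$ be the tautological bundle on a resolution of the main component of $\mathbf P(\mathcal G)$. Sections of $\mathcal G^*$ have locally bounded norm. Hence the metric on $\xi$ extends semipositively after adding an exceptional divisor to $\xi$. Apply (0.5b) to $(\rho+1)\xi$. This gives a subsheaf of full rank of $\mathcal G\otimes\det\mathcal G$, whose metric is a constant multiple of $h\otimes\det h$ almost everywhere. Now use (1). ∎

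## 1. Lelong numbers

We need a uniform version of the Skoda–Tian integrability theorem. The Monge–Ampère equation in the proof is of the type used in [DPS93].

**1.1 Proposition.** *There is $\gamma=\gamma(n)>0$ with the following property. Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$ and diameter at most $1$, with $\mathrm{Ric}(\omega)\ge-\gamma\omega$. Put $\mu=\omega^n/\int\omega^n$. Then $\int e^{-\gamma\varphi}d\mu\le2$ for every $\omega$-psh function $\varphi$ with $\sup\varphi=0$.*

**Proof.** If $\mathrm{Ric}\ge-1$ and the diameter is at most $D$, the Green function for the normalized measure is bounded below in terms of $n$ and $D$ [BM87, Theorem 3.2]. Writing $\bar u$ for the mean of $u$, we get
$$\Delta u\ge-n\ \Longrightarrow\ \sup u\le\bar u+C,\qquad\quad \int|u-\bar u|\le C\int|\Delta u| .\tag{$*$}$$
Let $C_0$ be such a constant for $D=1$. The constants below depend only on $n$, and $\gamma\le1/2$ will be small in terms of them.

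By regularization [BK07] we may take $\varphi$ smooth. If the assertion fails, we can multiply $\varphi$ by a number in $(0,1)$ so that $\int e^{-\gamma\varphi}d\mu=2$. By the theorem of Aubin and Yau there is a Kähler form $\omega'=\omega+i\partial\bar\partial\psi$ whose normalized volume form is
$$\mu'=e^{2\gamma\psi-\gamma\varphi}\mu .$$
Then $\mathrm{Ric}(\omega')\ge-2\gamma\omega'$ and $e^{2\gamma\sup\psi}\ge1/2$.

(A) *Every set of $\mu$-measure at least $3/4$ has $\mu'$-measure at least $1/8$.* Indeed, by $(*)$ the set $\{\psi\ge\sup\psi-4C_0\}$ has $\mu$-measure at least $3/4$. On this set $\mu'\ge\frac12e^{-8\gamma C_0}\mu\ge\frac14\mu$.

(B) *The diameter of $\omega'$ is bounded.* Let $d'$ be its distance. The segment inequality for $\omega$ [CC96, Theorem 2.11] gives
$$\iint d'(x,y)\,d\mu\, d\mu\le C\int(\mathrm{tr}_\omega\omega')^{1/2}d\mu\le C\sqrt n .$$
By (A), some $d'$-ball $B(x_0,C_1)$ has $\mu'$-measure at least $1/8$. Choose $R$ with $\big(\frac{R-C_1}{R+C_1}\big)^{2n}>7/8$, and suppose that $d'(x_0,y)=R$. For small $\gamma$, the Bishop–Gromov inequality shows that the annulus around $y$ with radii $R\pm C_1$ has measure less than $1/8$. But it contains our ball. Hence $\mathrm{diam}(\omega')\le2R$.

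(C) We can now apply $(*)$ to $\omega'$. The function $\Delta'\varphi$ is the difference of the traces of two semipositive forms in $[\omega']$, so $\int|\Delta'\varphi|d\mu'\le2n$. By (A), $\mu'\{\varphi\ge-4C_0\}\ge1/8$. Therefore $\int\varphi\,d\mu'\ge-C_2$.

Jensen's inequality gives $\int(2\psi-\varphi)d\mu'\ge0$. Since $\Delta'\psi\le n$, we obtain $\inf\psi\ge-C_3$. Thus
$$2=\int e^{-\gamma\varphi}d\mu=\int e^{-2\gamma\psi}d\mu'\le e^{2\gamma C_3},$$
which is false for small $\gamma$. ∎

**1.2 Corollary.** *Theorem B implies Theorem A.*

**Proof.** Scale the diameter to $1$ and suppose $\mathrm{Ric}(\omega)\ge-\varepsilon\omega$ with $\varepsilon\le\gamma$. Put $A_0=\frac{\varepsilon}{2\pi}[\omega]$. Then $-K_X+A_0$ is nef, and $\nu(A_0)\le\varepsilon n/\gamma$ by 1.1. Apply Theorem B to a rational class $A$ with $A-A_0$ and $2A_0-A$ ample. ∎

## 2. Fano fiber spaces

**(2.1)** We prove Theorem B by contradiction. Replacing $A$ by $2A$, we have a sequence of pairs $(X,A)$ of dimension $n$ such that $A$ and $A-K_X$ are ample, $\nu(A)\to0$, and $\alpha$ is not a submersion.

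We fix a non-principal ultrafilter and drop the index. All assertions are meant for almost all members of the sequence, and $C$ denotes constants independent of the index. A variety, linear group, representation or morphism is *bounded* if it is described by boundedly many polynomials of bounded degree in boundedly many variables. Such an object is the same thing as an object over the ultrapower of $\mathbf C$, an algebraically closed field of characteristic zero. Hence constructions such as equivariant resolution and linearization lead from bounded objects to bounded objects.

Let $f:X\dashrightarrow V$ be dominant. A prime divisor over $V$ is *marked* if its valuation is proportional to the restriction of the valuation of a prime divisor of $X$. Only finitely many marked divisors do not lie on $V$, and only finitely many prime divisors of $V$ are unmarked.

A smooth $V$, not necessarily complete, is *full* if all marked divisors lie on it. In this case line bundles and their semipositive metrics pull back to the complement of a set of codimension two in $X$, and extend to $X$. We call a $\mathbf Q$-line bundle $L$ on $V$ *small* if $CA-f^*L$ is pseudoeffective. Our principle is:

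> If $L$ is small, every semipositive metric on $f^*L$ has Lelong numbers $o(1)$. In particular, a small effective divisor has coefficients $o(1)$ at marked divisors.

**(2.2) The tower.** We construct rational fibrations $X=Z_0\dashrightarrow Z_1\dashrightarrow\dots\dashrightarrow Z_r$, boundaries $B_i$ on $Z_i$, and effective combinations $E_i$ of marked divisors over $Z_i$. Put $A_i=K_{Z_i}+B_i$. For a prime divisor $w$ over $Z_i$, let $b_w$ and $e_w$ be its coefficients in the crepant boundary $B_i$ and in $E_i$. The following will hold, with $\delta=\delta(n)>0$.

1. $(Z_i,B_i)$ is projective, $\mathbf Q$-factorial and $\delta$-lc. Moreover $B_i$ is big, $A_i$ is nef, and all prime divisors of $Z_i$ are marked.
2. $S_i=A_i+E_i$ is small on a full resolution of $Z_i$.
3. Every marked $w$ satisfies $b_w+e_w\ge0$, and it lies on $Z_i$ if and only if $b_w\ge e_w$.

Start with a general $B_0\sim A-K_X$ and $E_0=0$. If $K_{Z_i}$ is pseudoeffective, stop and put $r=i$.

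Otherwise let $s_i\in(0,1]$ be the least number such that $K_{Z_i}+s_iB_i$ is pseudoeffective. It is rational by [BCHM10]. Pass to a good minimal model of $(Z_i,s_iB_i)$, and then run a $K$-MMP over its ample model. We obtain a birational contraction $Z_i\dashrightarrow Z_i'$ and a Mori fiber space $Z_i'\to Y_i$ with general fiber $F_i$. The divisor $K_{Z_i'}+s_iB_i'$ is the pull-back of a semiample divisor $\bar A_i$ on $Y_i$.

Let $\Gamma_i$ be the crepant boundary of $(Z_i',s_iB_i')$. On high models,
$$\Delta_i:=B_i-\Gamma_i\ge0,\qquad \Delta_i\sim A_i-\bar A_i .$$
In particular $(Z_i',s_iB_i')$ is $\delta$-lc, and (0.2) applies to $F_i$.

For every marked $w$ over $Y_i$ we choose a marked $\tilde w$ over $Z_i$ whose valuation restricts to a positive multiple $m_{\tilde w}\,\mathrm{ord}_w$.

* If $w$ lies on $Y_i$, take $\tilde w$ on $Z_i'$ and put $e_w=0$.
* Otherwise take $\tilde w$ minimizing $\mathrm{coeff}_{\tilde w}(E_i+\Delta_i)/m_{\tilde w}$, and let $e_w$ be this minimum.

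This defines $E_{i+1}$. Its pull-back is at most $E_i+\Delta_i$ at all marked divisors, with equality at the $\tilde w$ of the second kind. By property 3,
$$\mathrm{coeff}_{\tilde w}(\Gamma_i+E_{i+1})\ge0\quad\text{for all }\tilde w.\tag{2.2.1}$$
So the discriminant of $\Gamma_i$ has coefficient at least $-e_w$ at $w$.

Choose an ample $H_{i+1}$ on $Y_i$ such that $A-f^*H_{i+1}$ is pseudoeffective. Add $H_{i+1}/2$ to the moduli part and represent the resulting nef and big class by a general effective divisor. Add also a general member of $|H_{i+1}/2|_{\mathbf Q}$. By (0.3), after decreasing $\delta$, we get a $\delta$-lc pair on $Y_i$ with log canonical divisor $\sim\bar A_i+H_{i+1}$ and with $b_w+e_w\ge0$.

Let $(Z_{i+1},B_{i+1})$ be a crepant $\mathbf Q$-factorial model extracting exactly the exceptional marked $w$ with $b_w\ge e_w$ [BCHM10, Corollary 1.4.3]. Properties 1 and 3 hold by construction. Property 2 holds because $S_{i+1}\sim\bar A_i+E_{i+1}+H_{i+1}$ and $S_i\sim\bar A_i+E_i+\Delta_i$.

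We now fix full smooth projective models $W_i$ which are log resolutions of $(Z_i,B_i)$ and $(Z_i',B_i')$, with morphisms $g_i:W_i\to W_{i+1}$. On $W_i$ put
$$N_i=S_i-K_{W_i}\sim B_i+E_i .$$
Call $i$ *good* if $i=r$ or $s_i\le1/2$.

**2.3 Lemma.** *If $i$ is good, then $N_i$ is small.*

**Proof.** Let $p:W_i\to Z_i$ be the resolution. Since $K_{Z_i}+B_i/2$ is pseudoeffective, so is $2A_i-p^*B_i$. Hence $p^*B_i$ is small. By property 3, $B_i+E_i\le2p^*B_i+2E_i$ at all marked divisors. ∎

**(2.4) Blocks.** Fix $j<r$, and let $l$ be the least good index greater than $j$. Until the end of Section 4 we study
$$\pi:W=W_j\longrightarrow Q=W_l ,$$
of relative dimension $d$.

The *test divisors* of $Q$ are the marked ones. For $j\le i<l$, the test divisors of $W_i$ are the prime divisors of $Z_i'$ dominating $Y_i$, together with the $\tilde w$ for test divisors $w$ of $W_{i+1}$. All but finitely many prime divisors are test divisors. A divisor whose image in $W_{i+1}$ or in $Q$ has codimension at least two is not a test divisor.

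Write $L\preceq L'$ if $L'-L\sim D$ for some $D$ with non-negative coefficients at all test divisors. This relation is preserved by $g_i^*$. By (2.2.1),
$$R_i:=S_{i+1}-K_{W_i}\sim\Gamma_i+E_{i+1}+H_{i+1}\succeq0,\qquad K_{W_i}+\Gamma_i^+\preceq\bar A_i+E_{i+1}\preceq S_{i+1}.$$

Let $j<i<l$, so that $s_i>1/2$. At a divisor $w$ of $Z_i'$ we have $e_w+(1-s_i)b_w\le3s_ib_w$. At the other test divisors $E_i+\Delta_i$ and $E_{i+1}$ agree. Therefore
$$S_i\preceq S_{i+1}+3R_i,\qquad N_i\preceq4R_i\qquad(j<i<l).\tag{2.4.1}$$

Put $R^{(i)}=R_i+\dots+R_{l-1}+S_l+N_l$. Then $S_i,N_i\preceq4R^{(i)}$ for $j<i\le l$. A divisor $L$ on $W$ is *tame* if $L\preceq CR^{(j)}$. For example, $K_W+\Gamma_j^+$ and the $-K_{W_i}$ with $j\le i\le l$ are tame.

Some ample divisor on $W$ is tame. Indeed $S_l\succeq H_l$, and after adding non-test divisors each $R_i$ becomes effective and $g_i$-big.

**2.5 Lemma.** *Let $j\le i<l$, let $k>0$ be rational, and let $L$ be a divisor on $W_{i+1}$. Let $x\in W_i$ be a very general point and $z=g_i(x)$. Suppose that $D\sim kR^{(i)}+L$ is non-negative at test divisors. Then there is $D'\sim CkR^{(i+1)}+L$, non-negative at test divisors, with*
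$$\mathrm{mult}_zD'\ge\mathrm{mult}_xD-Ck .$$
*The same holds after restricting the block to a general fiber over $Q$.*

**Proof.** Write $D\sim-kK_{W_i}+L'$ with $L'=L+k(S_{i+1}+R^{(i+1)})$. Put $\Theta=(1-c)\Gamma_i+\frac ckD$, with $c$ as in (0.2). Then
$$K_{W_i}+\Theta\sim(1-c)\bar A_i+\tfrac ckL' .$$
The push-forward of $D$ is effective on the generic fiber of $Z_i'\to Y_i$. By (0.2) we may therefore apply (0.3), and we do so on the blow-up of $W_{i+1}$ at $z$.

By (2.2.1), the discriminant has coefficient at least $-e_w$ at each test divisor $w$. At the exceptional divisor its coefficient is at least $\frac ck a-(\dim W_{i+1}-1)$, where $a$ is the multiplicity of $D$ along $g_i^{-1}(z)$. The moduli part plus $H_{i+1}$ is big, hence equivalent to an effective divisor.

It follows that $\frac ckL'+N_{i+1}$ is equivalent to a divisor which is non-negative at test divisors and has multiplicity at least $\frac cka$ at $z$. Multiplying by $k/c$ and using (2.4.1), we get $D'$ with $\mathrm{mult}_zD'\ge a$.

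Finally, expand an equation of a multiple $mD$ in local coordinates at $z$. Its leading coefficients are sections of $-mkK_{F_i}$. By (0.2), a non-zero one has order at most $Cmk$ at $x$. Thus $\mathrm{mult}_xD\le a+Ck$.

Smallness was not used, so the proof also applies to the restricted block. ∎

The slope argument in the next proof follows Ou [Ou23]. Wronskians are combined with cotangent slopes in a similar way in recent work on nonvanishing; see [Jet26].

**2.6 Proposition.** *Let $L$ be tame, and let $k$ be a positive integer with $kL$ integral. The following hold with constants independent of $k$ and $\mathcal V$.*

*(1) Non-zero sections of $kL$ on a very general fiber of $\pi$ have order at most $Ck$ at a very general point. Hence $\mathrm{rk}\,\pi_*(kL)\le Ck^d$.*

*(2) If $\mathcal V\subset\pi_*(kL)$ has rank $\rho>0$, then $\frac1{k\rho}\det\mathcal V$ is small.*

**Proof.** Iterating 2.5 on the fiber gives (1). Iterating it on $W$ and using 2.3 shows that a divisor on $Q$ with tame pull-back is small. So for (2) it suffices to prove tameness.

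Let $\mathcal F$ be the foliation defined by $\pi$, and put $\Lambda=K_{\mathcal F}+\Gamma_j^+$. As $K_{W/Q}-K_{\mathcal F}$ is effective, $\Lambda$ is tame. The divisor $K_W+\Gamma_j^+\sim\bar A_j+\Gamma_j^-$ is pseudoeffective, so (0.5d) applies. In particular $\Lambda$ is pseudoeffective.

Let $\beta$ be a movable class, and let $\mathcal G\subset\mathcal F$ be the part of the Harder–Narasimhan filtration with positive slopes. If $\mathcal G\neq0$, it is an algebraically integrable foliation. Hence in all cases
$$c_1(\mathcal F/\mathcal G)\cdot\beta=(K_{\mathcal G}+\Gamma_j^+)\cdot\beta-\Lambda\cdot\beta\ge-\Lambda\cdot\beta .$$
All slopes of $\mathcal F/\mathcal G$ are non-positive, so $\mu^{\max}_\beta(\mathcal F^*)\le\Lambda\cdot\beta$. By [GKP16] and [BDPP13], $N\Lambda-M$ is therefore pseudoeffective for every line bundle $M$ with a non-zero map to the reflexive hull of $(\mathcal F^*)^{\otimes N}$.

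By (1), the map from $\pi^*\mathcal V$ to the jets of $kL$ of order $\lceil Ck\rceil$ along $\mathcal F$ is generically injective. Take its $\rho$-th exterior power and pass to a graded piece. We get a non-zero map
$$\pi^*\det\mathcal V\to\mathcal O(\rho kL)\otimes(\mathcal F^*)^{\otimes N},\qquad N\le Ck\rho .$$
It is regular in codimension one, except along divisors whose image in $Q$ has codimension at least two. Thus $L+C\Lambda-\frac1{k\rho}\det\mathcal V$ is pseudoeffective up to non-test divisors. Adding a tame ample divisor finishes the proof. ∎

**2.7 Proposition.** *There are a tame line bundle $L$ and a subsheaf $\mathcal E\subset\pi_*L$ which defines a birational map on the general fiber, such that $\mathcal E\langle S\rangle$ has a semipositive metric for $S=C(S_l+N_l)$.*

**Proof.** For $j\le i<l$, take the crepant boundary of $(Z_i',(1+c)s_iB_i')$ on $W_i$, and let $\Theta_i$ be its horizontal positive part. By (0.2), $(W_i,\Theta_i)$ is klt, and $\Theta_i\preceq2R_i$. Put
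$$M_i=c^{-1}(K_{W_i/W_{i+1}}+\Theta_i+H_{i+1})\preceq c^{-1}(N_{i+1}+2R_i).$$
On the general fiber of $g_i$, this is the pull-back of $-K_{F_i}$ plus an effective exceptional divisor. Add suitable $g_i$-exceptional divisors to $M_i$. Then by (0.5a), the moving part of a multiple of $M_i$ restricts to the same multiple of $-K_{F_i}$.

Let $m$ be such that all $-mK_{F_i}$ are very ample. On a blow-up of $W$, the moving parts give $3nm\sum M_i\sim M+D$ with $M$ semiample and $D\ge0$.

Consider a curve in a fiber of $\pi$ through a very general point $x$. For some $i$, its image in $W_i$ is a curve in a fiber of $g_i$. A hyperplane section of $F_i$ through the image of $x$ shows that its $M$-degree is at least $3n$ times its multiplicity at $x$. So $M$ has Seshadri constant at least $3n$ at very general points of the fiber.

We have $-K_{W_i}=R_i-S_{i+1}$. By (2.4.1) there are bounded integers $0<k_j\ll k_{j+1}\ll\dots\ll k_{l-1}$ such that $L_0=-\sum k_iK_{W_i}$ satisfies $L_0+S\succeq3nm\sum M_i$. Add an integral combination of non-test divisors to $L_0$ and enlarge $D$. Then $L_0+S\sim M+D$ on a log resolution $\tilde W$, with $D\ge0$. Put
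$$L=K_{W/Q}+L_0,\qquad\mathcal E=\pi_*(K_{\tilde W/Q}+L_0-\lfloor D\rfloor).$$
Semipositivity follows from (0.5b). Birationality follows from the Seshadri bound and Kawamata–Viehweg vanishing [La04, §5.1]. ∎

## 3. Almost flat bundles

**(3.1)** Let $Q_0\subset Q$ be a full open subset contained in the image of the domain of $f:X\dashrightarrow Q$. We may remove subsets of codimension two from it. Lelong numbers do not decrease under pull-back, so semipositive metrics on small line bundles have Lelong numbers $o(1)$ on $Q_0$.

A vector bundle $\mathcal V$ on $Q_0$ is *almost positive* if $\mathcal V\langle S\rangle$ has a semipositive metric for some small $S$ which itself has a semipositive metric. Let $G$ be a bounded linear group. A principal $G$-bundle $P\to Q_0$ is *almost flat* if the bundle associated with every bounded representation is almost positive. In this case the line bundles associated with bounded characters are small.

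The sheaf $\mathcal E$ of 2.7 has bounded rank $\rho$ and small determinant, by 2.6. We may assume that it is locally free on $Q_0$. Its frame bundle is almost flat. Indeed $\mathcal E$ is almost positive, and so is $(\det\mathcal E)^{-1}$, with the twist $\det\mathcal E+\rho S$. Every irreducible representation of $GL_\rho$ is a quotient of a tensor product of these two.

Among all almost flat reductions of the frame bundle to bounded subgroups, choose one, $(P,G)$, for which first $\dim G$ and then the number of components of $G$ is minimal. Then $P$ is connected. Otherwise a component would be a smaller reduction, almost flat by induction of representations.

**3.2 Lemma.** *Let $\mathcal V$ be associated with a bounded representation $V$ of $G$.*

*(1) If $L$ is a small line bundle, a non-zero section of $\mathcal V\otimes L$ has no zeros.*

*(2) A saturated subsheaf $\mathcal F\subset\mathcal V$ with $-\det\mathcal F$ small is associated with a subrepresentation.*

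**Proof.** (1) The map $\mathcal V^*\langle S\rangle\to L\langle S\rangle$ induces a semipositive metric on $L+S$. At a zero of the section its Lelong number would be at least $1$.

(2) Passing to an exterior power, we may assume that $\mathcal F$ is a line bundle. By (1) it is a subbundle, so it defines an equivariant map $\phi:P\to\mathbf P(V)$ to the space of lines.

Let $p\in P$. The closure of the orbit of $\phi(p)$ is cut out by a subrepresentation $I\subset\mathrm{Sym}^eV^*$ with $e$ bounded. Evaluation gives a section of $\mathcal I^*\otimes\mathcal F^{-e}$ which vanishes at the image of $p$. By (1) it vanishes identically. So $\phi(P)$ lies in the orbit closure of each of its points, and is a single orbit $O$.

Hence $P$ reduces to the stabilizer $G'$ of a point of $O$, and $\mathcal F$ is associated with a character $\chi$ of $G'$. The quotient $\mathcal F^{-1}$ of $\mathcal V^*$ is almost positive, say with twist $S$. Then $\mathcal F$ is almost positive, with twist $S-\mathcal F$.

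A homogeneous bundle on the quasi-projective variety $O$ becomes globally generated after twisting by some $\mathcal O(k)$ with $k\geq 0$. So every bounded representation of $G'$ is a quotient of $\chi^k$ times a bounded representation of $G$, with $k$ bounded. The reduction is therefore almost flat, and $G'=G$ by minimality. ∎

Choose a bounded smooth projective compactification $\bar G$ of $G$, equivariant for left translations, with a very ample effective divisor $\partial$ whose support is $\bar G\setminus G$. Put $\bar P=P\times_G\bar G$, with projection $\varpi$ to $Q_0$.

**3.3 Proposition.** *Let $\mathcal N$ be small, let $b$ be a bounded positive integer, and fix $\eta>0$. Then for all divisible $m$, every non-zero section of $m(\mathcal N+b\partial)$ on $\bar P$ has order at most $\eta m$ at every point of $P$.*

**Proof.** Otherwise there are a bounded integer $t$ and an effective $D\sim t(\mathcal N+b\partial)$ with multiplicity at least $\dim P$ at a point $p\in P$. Then $\mathcal J(D)$ vanishes at $p$.

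By Nadel vanishing on the general fiber, the rank of $\varpi_*((K_{\bar P/Q_0}+k\partial)\otimes\mathcal J(D))$ is a non-zero polynomial in $k>tb$, of degree $\dim G$. Fix a bounded $k$ for which it is positive. Let $\mathcal G$ be the saturation of this sheaf in the bundle associated with $H^0(\bar G,K_{\bar G}+k\partial)$.

Since $P$ is almost flat, $\partial+S$ has a semipositive metric which is smooth on almost every fiber, for some small $S$. Combine its $(k-tb)$-th power with the metric defined by $D$, and apply (0.5b). We get a subsheaf $\mathcal F\subset\mathcal G$ whose sections vanish at $p$. It has full rank by the Ohsawa–Takegoshi theorem. For the small divisor $S'=t\mathcal N+(k-tb)S$, the twist $\mathcal F\langle S'\rangle$ is semipositive with the minimal extension property.

In particular $-\det\mathcal G$ is small. By 3.2, $\mathcal G$ is associated with a non-zero subrepresentation. Hence $\det\mathcal G$ is small too, and 0.6(1) gives $\mathcal F=\mathcal G$. But a non-zero $G$-invariant linear system has no base point on $G$. This is a contradiction. ∎

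**3.4 Proposition.** *Over $Q_0$, the variety $W$ is birational to $\bar W=P\times_GF$, where $F$ is a bounded smooth projective rationally connected $G$-variety. There is a bounded linearized very ample line bundle on $F$ whose associated bundle $H$ on $\bar W$ has tame transform on $W$.*

**Proof.** By 2.6(1), the image of the general fiber in $\mathbf P(\mathcal E)$ has bounded degree $e$. So it is cut out, as a set, by the kernel $\mathcal I$ of $\mathrm{Sym}^e\mathcal E\to\pi_*(eL)$. By 2.6(2) the image of this map has small determinant, so $-\det\mathcal I$ is small.

By 3.2, $\mathcal I$ is associated with a subrepresentation. This cuts out a bounded $G$-variety; let $F$ be an equivariant resolution of it. It is rationally connected, being birational to a tower of Fano fibrations. For $H$ take a bounded multiple of $\mathcal O(1)$ minus an effective invariant exceptional divisor. Its transform is at most a bounded multiple of $L$. ∎

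## 4. Exceptional divisors

The model $\bar W$ need not be full. We now repair this by equivariant blow-ups of $F$.

**(4.1)** Choose an effective $D\sim\bar A_j$ on $Y_j$ and put $\Xi=\Gamma_j-D$. Then $K_W+\Xi\sim0$, so $\Xi$ defines a crepant $\delta$-lc sub-pair on every birational model.

At marked divisors, property 3 gives $\Xi\ge-(E_j+\Delta_j+D)$. The effective divisor $E_j+\Delta_j+D\sim S_j$ is small. Hence
$$a(w,W,\Xi)\le1+o(1)\quad\text{for all marked }w.\tag{4.1.1}$$
Let $\Pi$ be the positive part of $\Xi$ on $\bar W$. We denote the projection of $\bar W$ again by $\pi$.

**4.2 Proposition.** *We have $\Pi\sim\sum c_\kappa\Lambda_\kappa+\pi^*\mathcal N$, where the $\Lambda_\kappa$ are associated with boundedly many bounded linearized line bundles on $F$, the $c_\kappa$ are bounded, and $\mathcal N$ is small.*

**Proof.** (A) Choose a basis $\Lambda_\kappa$ of $\mathrm{Pic}(F)^G_{\mathbf Q}$ consisting of bounded linearized bundles. Since $P$ is connected and $H^1(F,\mathcal O)=0$, such a decomposition of $\Pi$ exists with some $c_\kappa$ and $\mathcal N$.

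Let $\tilde W$ be a common log resolution of $(W,\Xi)$ and $\bar W$ over $Q_0$. Let $W^c$ be the log canonical model of the klt pair $(\tilde W,\Xi^+)$ over $\bar W$ [BCHM10]. By the bound on lengths of extremal rays,
$$L_t=K_{W^c/Q_0}+\Xi^++tH$$
is ample over $Q_0$ for $t>2n$.

Sections of its multiples give sections of multiples of $K_{W/Q}+\Gamma_j^++tH$, which is tame for bounded $t$. By 2.6(1), the volume of $L_t$ on the general fiber is bounded. Hence so are $L_t\cdot H^{d-1}$ and $\Pi\cdot H^{d-1}$ on that fiber. Effective classes of bounded degree on $F$ form a bounded set, so the $c_\kappa$ are bounded.

(B) We may assume that $W^c$ is flat over $Q_0$. For large divisible $k$, the class $\det\pi_*(kL_t)$ is a polynomial in $k$ with leading term
$$\frac{k^{d+1}}{(d+1)!}\,\pi_*(L_t^{d+1})$$
by [KM76]. So $\pi_*(L_t^{d+1})$ is small for bounded $t>2n$, by 2.6.

For some small $S$, the bundle $H+S$ has a semipositive metric which is smooth on almost every fiber. By (0.5c) on $\tilde W$, the twist $\pi_*(kL_t)\langle ktS\rangle$ is semipositive. So $-\pi_*(L_t^{d+1})$ is small as well.

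Now $\pi_*(L_t^{d+1})$ is a polynomial in $t$ of degree at most $d+1$. By interpolation, its coefficients and their negatives are small. The coefficient of $t^d$ shows that $\pi_*((K_{\bar W/Q_0}+\Pi)\cdot H^d)$ is small.

The classes $\pi_*(K_{\bar W/Q_0}\cdot H^d)$ and $\pi_*(\Lambda_\kappa\cdot H^d)$ are alternating sums of determinants of cohomology. They are thus associated with bounded characters, so they and their negatives are small. It follows that $(H|_F)^d\,\mathcal N$ is small. ∎

**4.3 Proposition.** *There is an equivariant smooth projective modification $F'\to F$ such that $P\times_GF'$ is full.*

**Proof.** Pull $\Xi$ and $\Pi$ back by the smooth map $P\times F\to\bar W$. Write $a(v)$ and $a_\Xi(v)$ for the log discrepancies on $P\times F$ without and with this boundary. Fix $0<\eta<\min(1/3,\delta/2)$.

Let $w$ be a marked divisor which is exceptional over $\bar W$, and let $v$ be the valuation of a component of its pull-back. Then $a(v)\ge2$, and $a_\Xi(v)\le1+\eta$ by (4.1.1).

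The restriction of $v$ to $\mathbf C(F)$ is either trivial or equal to $k\cdot\mathrm{ord}_E$, for a prime divisor $E$ over $F$ and an integer $k\ge1$. Accordingly, let $v_0$ be the trivial valuation or $k\cdot\mathrm{ord}_{P\times E}$. If the functions $u_\kappa$ on $P$ are linearly independent, and the $h_\kappa$ are functions on $F$, then
$$v_0\Big(\sum u_\kappa\otimes h_\kappa\Big)=\min v(h_\kappa).$$
In particular $v_0\le v$ on effective divisors. Put $\lambda=a(v)-a(v_0)\in\mathbf Z$. We shall prove that $v=v_0$.

(A) Take local coordinates $p_1,p_2,\dots$ on $P$ at a point in the image of the center of $v$. We claim that $\lambda\ge0$ and that, for all rational functions $h$,
$$v(\partial h/\partial p_i)\ge v(h)-\lambda.$$

Choose coordinates $z_1,\dots,z_d$ at a general point of $E$, with $E=\{z_1=0\}$. The forms $dp_i$, $dz_1/z_1$, $dz_2,\dots,dz_d$ lie in the lattice of logarithmic 1-forms along $v$. If $v_0$ is trivial, use coordinates at a general point of $F$ and $dz_1$ in place of $dz_1/z_1$.

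The wedge product of these forms has logarithmic order $\lambda$. So they span a sublattice of colength $\lambda$. The dual vector fields therefore have poles of order at most $\lambda$ as logarithmic vector fields. This proves the claim.

(B) Let $s=\sum u_\kappa\otimes h_\kappa$, with the $u_\kappa$ regular at the chosen point and having linearly independent $\ell$-jets there. Then each $h_\kappa$ is an $\mathcal O_P$-linear combination of the derivatives of $s$ of order at most $\ell$ in the $p_i$. By (A),
$$v_0(s)\le v(s)\le v_0(s)+\ell\lambda .\tag{4.3.1}$$
Some $\ell$ works for every $s$. Hence $\lambda=0$ implies $v=v_0$.

(C) Apply this to the section $s$ defining $m\Pi$, with $m$ divisible and with both families $u_\kappa$, $h_\kappa$ linearly independent. By 4.2, the $u_\kappa$ are sections of $m\mathcal N$ on $P$.

Their poles on $\bar P$ are at most $Cm\partial$. Indeed, locally over $Q_0$ they are combinations of matrix coefficients of the representation $H^0(F,\sum mc_\kappa\Lambda_\kappa)$. The action map $\bar G\times F\dashrightarrow F$ is defined in codimension one, and each linearization has zeros and poles of bounded order along $\partial\times F$.

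By 3.3 we may therefore take $\ell\le\eta m$. So $v(\Pi)\le v_0(\Pi)+\eta\lambda$, and
$$a_\Xi(v_0)=a(v_0)-v_0(\Pi)+v_0(\Xi^-)\le a_\Xi(v)-(1-\eta)\lambda\le1+\eta-(1-\eta)\lambda .$$
If $v_0$ is trivial, the left side is $0$ and $\lambda=a(v)\ge2$, which is impossible. So $v_0$ is non-trivial and the left side is at least $\delta>2\eta$. As $\lambda$ is an integer, $\lambda=0$.

Thus $v=\mathrm{ord}_{P\times E}$. The finitely many divisors $E$ obtained in this way form a $G$-invariant set. Repeated blow-ups of their centers and equivariant resolutions give a model $F'$ on which they all lie. ∎

## 5. The Main Theorem

**(5.1)** Put $T=\mathrm{Alb}(X)$. The fibers in the tower are rationally connected and the $Z_i$ have rational singularities. So $T$ is the Albanese variety of every $Z_i$ and $W_i$. By (2.1) there are a point $x\in X$ and a constant vector field $\xi$ on $T$ which is not in the image of $d\alpha_x$.

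A *flow at level $i$* is a meromorphic map $\tau:U\times\mathbf D\dashrightarrow W_i$, where $U$ is a neighborhood of $x$ and $\mathbf D$ is a disc, with the following properties.

* For $u$ outside a set of codimension two, $\tau$ is holomorphic at $(u,0)$, and $\tau(u,0)$ is the image of $u$ in $W_i$.
* The image of $\tau(u,t)$ in $T$ is $\alpha(u)+t\xi$.

Here $W_i$ may be replaced by any full model, since two full models are isomorphic at the generic points of all marked divisors.

**5.2 Lemma.** *There is a flow at level $r$.*

**Proof.** By (0.4), $|NK_{Z_r}|$ has a member for some bounded $N$. This member is small and integral, and its components are marked. So it is zero, and $NK_{Z_r}$ is trivial.

Consequently the effective divisor $p^*B_r+E_r\sim S_r$ is small, where $p:W_r\to Z_r$. For a marked $w$, property 3 gives
$$a(w,Z_r,0)=1-b_w+\mathrm{ord}_w(p^*B_r)\le1+e_w+\mathrm{ord}_w(p^*B_r)=1+o(1).$$
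This number lies in $\frac1N\mathbf Z$, so it is at most $1$.

A klt variety has only finitely many exceptional divisors of log discrepancy at most $1$. So the connected group $\mathrm{Aut}^0(Z_r)$ preserves each of them, and it acts on some full smooth projective model.

By [Am05, Theorem 4.1], the Albanese map of $Z_r$ becomes a product after a finite étale base change. Averaging a lift of $\xi$ over the Galois group, we obtain a vector field $\tilde\xi$ on $Z_r$ over $\xi$. Take $\tau(u,t)=\exp(t\tilde\xi)\cdot f(u)$ on the equivariant model. ∎

**5.3 Proposition.** *In the situation of (2.4), a flow at level $l$ gives a flow at level $j$.*

**Proof.** Let $\tau$ be a flow to $Q$. Let $\Sigma\subset U\times\mathbf D$ be the analytic set where $\tau$ is not a holomorphic map to $Q_0$. It meets $U\times0$ in codimension at least two. After shrinking, it has codimension at least two in $U\times\mathbf D$. We shall trivialize $\tau^*P$ outside $\Sigma$, near $(x,0)$.

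(A) Let $\mathcal V$ be associated with a bounded faithful representation $V$ of $G$, and let $\mathcal V\langle S\rangle$ be semipositive with $S$ small. Since $\tau$ is meromorphic, $\tau^*\mathcal V$ extends to a reflexive sheaf.

The Lelong number at $(x,0)$ of the pulled back determinant weight is at most that of its restriction to $U\times0$. The restriction is a weight of a semipositive metric on $f^*\det(\mathcal V\langle S\rangle)$ over $X$. So this number is $o(1)$. By 0.6(2), the extension of $\tau^*\mathcal V$ is free near $(x,0)$. Fix a frame.

(B) By Chevalley's theorem, $G$ is the stabilizer in $GL(V)$ of a line in a bounded representation $V'$. Let $O\subset\mathbf P(V')$ be the orbit of this line, and $\mathcal L$ the associated line bundle. The inclusion $\tau^*\mathcal L\to V'\otimes\mathcal O$ extends holomorphically across $\Sigma$. Outside $\Sigma$ it defines a map $\psi$ to $O$.

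Let $I\subset\mathrm{Sym}^eV'^*$, with $e$ bounded, be a $GL(V)$-invariant space of forms cutting out $\bar O\setminus O$. Evaluation gives a non-zero section of $\mathcal I^*\otimes\mathcal L^{-e}$ on $Q_0$. Its pull-back extends across $\Sigma$. A zero at $(x,0)$ would give, as in 3.2(1), a semipositive metric on a small line bundle on $X$ with Lelong number at least $1$ at $x$.

So $\psi$ extends holomorphically near $(x,0)$, with values in $O$. Lifting it locally to $GL(V)$, we obtain a meromorphic lift $\sigma$ of $\tau$ to $P$ which is holomorphic outside $\Sigma$.

(C) Let $P\times_GF'$ be the full model of 4.3. Write the image of $u\in U$ in this model as $[\sigma(u,0),\phi(u)]$, where $\phi:U\dashrightarrow F'$ is meromorphic. Then $(u,t)\mapsto[\sigma(u,t),\phi(u)]$ is a flow at level $j$. ∎

**5.4 Proof of Theorems A and B.** Start with 5.2. Apply 5.3 successively to the good indices in decreasing order, and finally to $j=0$. We obtain a flow $\tau:U\times\mathbf D\dashrightarrow X$.

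Its derivative in $t$ at $t=0$ is a holomorphic vector field outside a subset of codimension two of $U$, and this vector field lifts $\xi$. By Hartogs' theorem it extends to $U$. So $\xi$ lies in the image of $d\alpha_x$, contrary to (5.1).

Hence $\alpha$ is a submersion as soon as $\nu(A)\le\varepsilon'(n)$. Its image is then open and compact, so $\alpha$ is surjective. This proves Theorem B, and Theorem A follows by 1.2. ∎
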